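\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsfonts}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}{Corollary}
\theoremstyle{definition}
\newtheorem{remark}{Remark}

\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\V}{\mathbb V}
\newcommand{\ra}{\rightarrow}

\begin{document}

\title[Arithmeticity of Symplectic Monodromy Groups]{Arithmeticity of
Symplectic Monodromy Groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass{Primary 14D05, 22E40; Secondary 14D07, 11F06, 14J32}


\begin{abstract}
We prove that a Zariski dense monodromy group in $Sp_{2n}(\Z)$, one of
whose local monodromies is a transvection, has finite index unless the
local system comes from a curve. Thus the arithmeticity question of
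Griffiths and Schmid has a positive answer for all such families with at
least {\bf two} moduli.
\end{abstract}

\maketitle

\section{Introduction}

This paper is concerned with the question of Griffiths and Schmid
\cite{GS}, whether the monodromy group of a family of smooth projective
varieties has finite index in the integral points of its Zariski closure.
The group is called {\bf arithmetic} if it has, and {\bf thin} otherwise.
We settle the question for the part of the odd cohomology which is
generated by the vanishing cycle of a node, provided that this part
depends on at least two moduli: the monodromy is then always arithmetic.
The number two cannot be lowered.\\

Thin monodromy groups were found by Deligne and Mostow \cite{DM} and by
Nori \cite{N}; see \cite{Sar} for a survey. Brav and Thomas \cite{BT}
showed that the monodromy group of the mirror quintic threefolds is thin,
although it is Zariski dense in $Sp_4$ and contains a Picard--Lefschetz
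transformation. More examples of this kind are in \cite{BDN}; they are
all families with one parameter. Arithmeticity is known for hyperelliptic
curves \cite{A}, complete intersections \cite{B}, many cyclic covers of
the line \cite{V2}, some Kodaira fibrations \cite{ST}, and many
hypergeometric groups (see \cite{SiV} and, for recent examples,
\cite{Sah}). These results, like Janssen's theorem on vanishing lattices
\cite{J}, require one to know some elements of the group, or some
vanishing cycles, together with their mutual position. The following
theorem requires only the Jordan form of {\bf one} local monodromy. (The
terms used are recalled at the end of this section.)

\begin{theorem}\label{main}
Let $S$ be a smooth connected quasi-projective variety over $\C$, and let
$\V$ be a local system of symplectic lattices on $S$, with fibre
$\Lambda$ and Zariski dense monodromy group $\Gamma\subset Sp(\Lambda)$.
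Suppose that some local monodromy of $\V$ is a transvection. Then at
least one of the following holds.
\begin{enumerate}
\item $\Gamma$ has finite index in $Sp(\Lambda)$.
\item On a dense Zariski open subset of a finite \'etale cover of $S$,
the local system $\V$ is the pull back, under a morphism, of a local
system on a {\bf curve}.
\end{enumerate}
\end{theorem}

For variations of Hodge structure, the second alternative is ruled out by
the period map, and Zariski density need not be assumed. Let us call a
variation {\bf simple} if it has no proper non-zero rational
sub-variation on any connected finite \'etale cover of $S$.

\begin{theorem}\label{hodge}
Let $\V$ be a simple polarised integral variation of Hodge structure of
odd weight on $S$. Suppose that some local monodromy is a transvection,
and that the period map has rank at least two at some point. Then the
monodromy group has finite index in $Sp(\Lambda)$.
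\end{theorem}

\begin{corollary}\label{cy}
Let $\mathcal X\ra S$ be a smooth projective family of Calabi--Yau
threefolds, whose Kodaira--Spencer map is onto at some point. Suppose
that the family has a conifold degeneration, that is, some local
monodromy on $H^3$ is a transvection. If $h^{2,1}\geq 2$, then the
monodromy group has finite index in the symplectic group of
$H^3(\mathcal X_s,\Z)/\mathrm{torsion}$.
\end{corollary}

\begin{corollary}\label{abelian}
Let $\mathcal A\ra S$ be a polarised abelian scheme with simple geometric
generic fibre, whose image in the moduli space has dimension at least
two. Suppose that along some curve in $S$ it has a semi-stable
degeneration of toric rank one. Then the monodromy group has finite index
in the symplectic group of $H_1(\mathcal A_s,\Z)$.
\end{corollary}

The proof starts from an idea of Sharma and Venkataramana \cite{SV}. To
show that three elements generate an arithmetic group, they take one
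unipotent element, move it about by a suitable element of a parabolic
subgroup containing it, and so obtain lattices in enough root groups. By
a theorem of Venkataramana \cite{V1}, the highest root and a second
highest root are enough, and of the rest of the group one needs only
Zariski density.\\

In \cite{SV} the element of the parabolic subgroup is chosen to be
generic. In a monodromy group we are not free to choose. Our first
observation (Proposition \ref{stabiliser}) is that when the unipotent
element is a symplectic transvection $T$, genericity is not needed:
$\Gamma$ is arithmetic as soon as $\langle T\rangle$ has infinite index
in the intersection of $\Gamma$ with the parabolic subgroup attached to
$T$. An element of this intersection which satisfies a congruence can be
corrected by a power of $T$ so that it takes a vanishing cycle to an
orthogonal one. This gives the two root groups, as in the work of Singh
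and Venkataramana \cite{SiV}.\\

It remains to find such an element, and it is provided by the boundary
of $S$. If there is none, then the monodromy is cyclic near a whole
connected component of the boundary divisor. On a finite cover there are
three such components. The Hodge index theorem and a theorem of Totaro
\cite{T} show that they are fibres of a map to a curve, and the local
system descends to this curve. The principle that three ends force a
fibration over a curve is familiar in K\"ahler geometry; see
\cite{NR}.\\

We do not decide which families with one modulus are thin, and we prove
nothing about families in which no local monodromy is a transvection.\\

The following notation is used throughout. $\Lambda$ is a free abelian
group of rank $2n\geq 2$, with a non-degenerate alternating form
$\omega:\Lambda\times\Lambda\ra\Z$, not necessarily unimodular. We put
$V=\Lambda\otimes\Q$. A {\bf transvection} is a map
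\[
T_{v,\lambda}(x)=x+\lambda\,\omega(v,x)\,v\qquad
(v\in V\setminus\{0\},\ \lambda\in\Q^*).
\]
The vector $v$ is called a {\bf direction} of the transvection, and of
any subgroup $\Gamma\subset Sp(\Lambda)$ containing it. We have
$T_{v,\lambda}^k=T_{v,k\lambda}$ and
$gT_{v,\lambda}g^{-1}=T_{gv,\lambda}$ for $g\in Sp(V)$. If $\Gamma$ is
Zariski dense in $Sp(V)$ and $v\neq 0$, then the orbit $\Gamma v$ is
Zariski dense in $V$.\\

Let $\Delta$ be the unit disc, and let $\Delta\setminus\{0\}\ra S$ be a
holomorphic map which extends to a holomorphic map from $\Delta$ to one
(hence every) projective compactification of $S$. The monodromy of $\V$
along a loop around $0$ is called a {\bf local monodromy} of $\V$. It is
an element of $\Gamma$, defined up to conjugacy.

\section{Preliminary results on transvections}

In this section $\Gamma$ is any Zariski dense subgroup of $Sp(\Lambda)$.

\subsection{The two highest roots}
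Fix a non-zero vector $e\in V$. For $y\in e^{\perp}$, define
$E(y)\in Sp(V)$ by
\[
E(y)x=x+\omega(e,x)\,y+\omega(y,x)\,e .
\]
Multiplying out, one finds
$E(y)E(y')=E\big(y+y'+\frac12\omega(y,y')e\big)$. Hence
\begin{equation}\label{commutator}
[E(y),E(y')]=E\big(\omega(y,y')\,e\big).
\end{equation}
If $g\in Sp(V)$ fixes $e$, then $gE(y)g^{-1}=E(gy)$.

Suppose that $y\in e^\perp$ is not a multiple of $e$; then $n\geq 2$.
Take a symplectic basis of $V$ whose first isotropic half begins with
$e,y$. For the corresponding torus and ordering, $E(\Q e)$ is the root
group of the highest root $2\varepsilon_1$, and $E(\Q y)$ is that of the
second highest root $\varepsilon_1+\varepsilon_2$. The criterion of
\cite[Theorem 3.5]{V1}, which is recalled in \cite[Section 3.3]{SV},
therefore reads as follows.

\begin{proposition}[Venkataramana]\label{roots}
Let $e,y\in V$ be linearly independent, with $\omega(e,y)=0$. If $\Gamma$
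contains a non-trivial element of $E(\Q e)$ and a non-trivial element of
$E(\Q y)$, then $\Gamma$ has finite index in $Sp(\Lambda)$.
\end{proposition}

The next lemma is a form of \cite[Theorem 1.2]{SiV}. We include the
deduction from Proposition \ref{roots}.

\begin{lemma}\label{orthogonal}
If $\Gamma$ has two linearly independent directions $a,b$ with
$\omega(a,b)=0$, then $\Gamma$ has finite index in $Sp(\Lambda)$.
\end{lemma}

\begin{proof}
By Zariski density there is $d\in\Gamma a$ such that $\omega(d,a)$ and
$\omega(d,b)$ are both non-zero. Multiply $b$ by a rational number so
that they are equal, and put $e=b-a$. Then $e$ and $a$ are linearly
independent, and $\omega(e,a)=\omega(e,d)=0$. Taking powers, we find a
single $\mu\in\Q^*$ such that $T_{a,\mu}$, $T_{b,\mu}$ and $T_{d,\mu}$
all lie in $\Gamma$. Since $\omega(a,b)=0$,
\[
T_{b,\mu}T_{a,\mu}^{-1}x=x+\mu\,\omega(a+e,x)(a+e)-\mu\,\omega(a,x)a
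=E(y)x,
\]
where $y=\mu(a+\frac12e)$. Thus $E(y)\in\Gamma$.

Put $y'=T_{d,\mu}y$. As $T_{d,\mu}$ fixes $e$, we also have
$E(y')\in\Gamma$. Moreover
\[
\omega(y,y')=-\mu\,\omega(d,y)^2=-\mu^3\omega(d,a)^2\neq 0 .
\]
By (\ref{commutator}), $\Gamma$ contains a non-trivial element of
$E(\Q e)$, and Proposition \ref{roots} applies.
\end{proof}

\subsection{The stabiliser of a direction}

\begin{proposition}\label{stabiliser}
Suppose that $\Gamma$ has {\bf infinite} index in $Sp(\Lambda)$ and
contains a transvection $T$ with direction $v$. Then $\langle T\rangle$
has finite index in the group $\Gamma_v=\{z\in\Gamma: zv=v\}$.
\end{proposition}

\begin{proof}
After scaling $v$ and replacing $T$ by a power, we may assume that
$T=T_{v,\lambda}$ with $v\in\Lambda$ and $\lambda\in\Z$. By Zariski
density, $\Gamma v$ contains a basis $a_1,\dots,a_{2n}$ of $V$ for which
all the integers $c_i=\omega(v,a_i)$ are non-zero. Put
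$m=\lambda c_1^2\cdots c_{2n}^2$, and let $\Gamma_v(m)$ be the subgroup
of those $z\in\Gamma_v$ with $(z-1)\Lambda\subset m\Lambda$. It has
finite index in $\Gamma_v$.

Fix $z\in\Gamma_v(m)$ and an index $i$. Since $z$ fixes $v$, we have
$\omega(v,za_i)=c_i$. Hence, for $k\in\Z$,
\[
T^kza_i=za_i+k\lambda c_i\,v,\qquad
\omega(a_i,T^kza_i)=\omega(a_i,za_i)-k\lambda c_i^2 .
\]
Now $\omega(a_i,za_i)=\omega(a_i,(z-1)a_i)$ is divisible by $m$. We can
therefore choose the integer $k$ so that $b=T^kza_i$ is orthogonal to
$a_i$.

Both $a_i$ and $b$ lie in $\Gamma v$, so they are directions of $\Gamma$.
By Lemma \ref{orthogonal} they are proportional. Since
$\omega(v,b)=\omega(v,a_i)\neq 0$, they are equal. Thus
$za_i-a_i\in\Q v$.

This holds for every $i$. Hence $zx=x+\ell(x)v$ for a linear form $\ell$
on $V$. As $z$ preserves $\omega$, we get
$\ell(x)\omega(v,x')=\ell(x')\omega(v,x)$ for all $x,x'$, so $\ell$ is a
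multiple of $\omega(v,\cdot)$. Thus $z$ is the identity or a transvection
with direction $v$. The elements of $Sp(\Lambda)$ of this kind form an
infinite cyclic group, in which $\langle T\rangle$ has finite index. The
proposition follows.
\end{proof}

A line in $V$ spanned by a direction of $\Gamma$ will be called a
{\bf vanishing line} of $\Gamma$. We write $Z_L$ for the stabiliser in
$\Gamma$ of a vanishing line $L$.

\begin{lemma}\label{cyclic}
Suppose that $\Gamma$ has infinite index in $Sp(\Lambda)$ and acts
trivially on $\Lambda/p\Lambda$ for some prime $p\geq 3$. Let $L$ be a
vanishing line. Then $Z_L$ is infinite cyclic. If
$z\in Z_L\setminus\{1\}$, then $L$ is the only vanishing line preserved
by $z$, and the centraliser of $z$ in $\Gamma$ is $Z_L$.
\end{lemma}

\begin{proof}
Let $v$ generate $L\cap\Lambda$. An element of $Z_L$ takes $v$ to
$\pm v$, and the sign is positive by the congruence condition. So
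$Z_L=\Gamma_v$. This group is torsion free by Minkowski's lemma, and has
an infinite cyclic subgroup of finite index by Proposition
\ref{stabiliser}. Hence it is infinite cyclic. Consequently some power of
$z$ is a transvection with direction $v$. This property determines $L$ in
terms of $z$. In particular, an element which commutes with $z$ preserves
$L$.
\end{proof}

\section{Some results on divisors}

\subsection{Notation}
Let $X$ be a smooth connected complex projective variety of dimension
$r\geq 2$, and let $H$ be an ample divisor. For divisors $A,A'$ on $X$
put
\[
(A,A')=A\cdot A'\cdot H^{r-2}.
\]
By the Hodge index theorem, this form is non-degenerate, with exactly one
positive square, on the subspace of $H^2(X,\R)$ spanned by divisors.
Hence two non-zero divisor classes which are orthogonal, and whose
squares are both non-negative, are proportional. Recall also that a
non-zero effective divisor has non-zero class, and that $(A,A')\geq 0$
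for effective divisors without a common component.

A {\bf meridian} of an irreducible component of a divisor is a small
positively oriented loop around a general point of that component.

\subsection{A criterion for a fibration}
We use the following result \cite[Theorem 2.1]{T}.

\begin{proposition}[Totaro]\label{totaro}
Let $A_1,A_2,A_3$ be non-zero, connected, pairwise disjoint effective
divisors on $X$, whose classes lie on a line in $H^2(X,\Q)$. Then there
is a morphism $f$ from $X$ onto a smooth projective curve, with connected
fibres, such that each $A_j$ is a positive rational multiple of a fibre
of $f$.
\end{proposition}

\begin{proposition}\label{fibration}
Suppose that $X$ contains three pairwise disjoint, non-empty, connected
divisors with simple normal crossings. Suppose that for each of them, say
$D$, there are an open neighbourhood $U$ of $D$ in the classical
topology, and a class $\chi\in H^1(U\setminus D,\Z)$ which is non-zero on
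the meridian of every component of $D$. Then there is a morphism from $X$
onto a smooth projective curve, with connected fibres, such that each of
the three divisors is the support of a fibre.
\end{proposition}

\begin{proof}
Let $D$ be one of the three divisors, with components $D_i$, and let
$m_i\neq 0$ be the value of $\chi$ on the meridian of $D_i$. Put
$F=\sum m_iD_i$. Consider the exact sequence
\[
H^1(U\setminus D,\Z)\ra H^2(U,U\setminus D,\Z)\ra H^2(U,\Z).
\]
The middle group is free on the classes of the $D_i$, and the image of
$\chi$ in it is, up to sign, the class of $F$. So the class of $F$
vanishes on $U$, and hence on every $D_i$. Thus $(F,D_i)=0$ for all $i$.

Write $F=F^+-F^-$, where $F^{\pm}$ are effective (possibly zero) and have
no common component. From $(F,F^{\pm})=0$ we get
\[
(F^+,F^+)=(F^+,F^-)=(F^-,F^-).
\]
The divisor $A=F^++F^-$ is effective, its support is all of $D$, and
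$(A,A)=4(F^+,F^-)\geq 0$.

In this way we obtain three non-zero connected effective divisors with
non-negative squares. They are disjoint, hence orthogonal. By the Hodge
index theorem their classes are proportional, and Proposition
\ref{totaro} applies.
\end{proof}

\section{Local systems with thin monodromy}

In this section we prove Theorem \ref{main}. We assume that $\Gamma$ has
infinite index in $Sp(\Lambda)$, and deduce the second alternative. We
may assume that $\dim S\geq 2$.

\subsection{Passing to a finite cover}\label{cover}
Let the transvection $T$ be a local monodromy, with a direction $v$ which
is primitive in $\Lambda$. Choose $\gamma_1,\gamma_2,\gamma_3\in\Gamma$
such that the vectors $v_j=\gamma_jv$ are pairwise linearly independent.
Choose a prime $p\geq 3$ such that they remain so modulo $p$. Let
$\Gamma'$ be the kernel of the action of $\Gamma$ on $\Lambda/p\Lambda$,
and $S'\ra S$ the corresponding finite Galois \'etale cover. The group
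$\Gamma'$ is Zariski dense and of infinite index in $Sp(\Lambda)$. The
three lines $L_j=\Q v_j$ lie in distinct $\Gamma'$-orbits, since the
$v_j$ are primitive and span distinct lines modulo $p$.

Take $k\geq 1$ with $T^k\in\Gamma'$. After composition with
$t\mapsto t^k$, the punctured disc which defines $T$ lifts to $S'$. Every
lift extends across $0$ as a map to the normalisation in $S'$ of a
projective compactification of $S$, because this normalisation is finite
over the compactification. The various lifts have the monodromies
$\gamma T^k\gamma^{-1}$, $\gamma\in\Gamma$. In particular, the three
transvections $\gamma_jT^k\gamma_j^{-1}$ are local monodromies on $S'$.

We replace $S$ by $S'$ and $\Gamma$ by $\Gamma'$. Thus, {\bf for the rest
of this section, Lemma \ref{cyclic} applies to $\Gamma$, and there are
three local monodromies which are transvections along lines
$L_1,L_2,L_3$ in distinct $\Gamma$-orbits}.

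\subsection{The boundary}
Choose a smooth projective compactification $X$ of $S$ such that
$B_0=X\setminus S$ is a divisor with simple normal crossings. Let $B$ be
the union of those components of $B_0$ whose meridians have non-trivial
monodromy. The map $\pi_1(S)\ra\pi_1(X\setminus B)$ is onto, and its
kernel is normally generated by the meridians of the other components.
Hence $\V$ extends to $X\setminus B$, with the same monodromy group.

For $x\in X$, let $P_x$ be a small coordinate polydisc around $x$, in
which $B$ is a union of coordinate hyperplanes. Let $M_x\subset\Gamma$ be
the monodromy group of $\V$ on $P_x\setminus B$. It is defined up to
conjugacy, is abelian, and is generated by the monodromies of the
meridians of the components of $B$ through $x$.

Call a component of $B$ {\bf nodal} if the monodromy of its meridian lies
in $Z_L$ for some vanishing line $L$. If $x$ lies on such a component,
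then by Lemma \ref{cyclic} the whole of $M_x$ lies in $Z_L$ for a unique
vanishing line $L$. So every component of $B$ through $x$ is nodal.
Therefore the union of the nodal components is a union of {\bf connected}
components of $B$. We call these connected components nodal as well.

\begin{lemma}\label{end}
Every nodal connected component $D$ of $B$ has a connected open
neighbourhood $U$, with $U\cap B=D$, such that the monodromy group of
$\V$ on $U\setminus D$ lies in $Z_L$ for a vanishing line $L$. The
$\Gamma$-orbit of $L$ depends only on $D$.
\end{lemma}

\begin{proof}
For $x\in D$, the unique vanishing line preserved by $M_x$ defines a
local subsystem $\mathbb L_x$ of rank one in $\V\otimes\Q$ on
$P_x\setminus B$. Let $x'\in D\cap P_x$. The group $M_{x'}$ is a
non-trivial subgroup of $M_x$. By the uniqueness in Lemma \ref{cyclic},
$\mathbb L_x$ and $\mathbb L_{x'}$ agree near $x'$.

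Fix a Riemannian metric on $X$, and write $N(x,\epsilon)$ for the open
ball of radius $\epsilon$. Since $D$ is compact, there is $\epsilon>0$
such that every ball $N(x,3\epsilon)$ with $x\in D$ is contained in some
$P_y$ with $y\in D$. Let $U$ be the union of the balls $N(x,\epsilon)$,
$x\in D$. Then $U$ is connected and $U\cap B=D$. Removing a divisor does
not disconnect a complex manifold, so $U\setminus D$ and the sets
$N(x,\epsilon)\setminus D$ are connected.

On $N(x,\epsilon)\setminus D$ there is thus exactly one local subsystem
which agrees with $\mathbb L_x$ near $x$. It is the restriction of
$\mathbb L_y$, for any $y\in D$ with $N(x,\epsilon)\subset P_y$. If two
of the balls meet, then both lie in one $P_y$, so the two subsystems
agree on the intersection. They therefore glue to a local subsystem on
$U\setminus D$, whose fibre $L$ is a vanishing line. This proves the
first assertion. The second holds because $L$ is, up to $\Gamma$, the
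vanishing line preserved by $M_x$, for any $x\in D$.
\end{proof}

\begin{lemma}\label{three}
The divisor $B$ has at least three nodal connected components.
\end{lemma}

\begin{proof}
For $j=1,2,3$, let $x_j\in X$ be the centre of a disc whose local
monodromy is a transvection along $L_j$, as in \ref{cover}. Up to
conjugacy, this transvection lies in the abelian group $M_{x_j}$. Hence
$x_j\in B$ and $M_{x_j}\subset Z_{L_j}$. So $x_j$ lies on a nodal
connected component, and the orbit attached to this component by Lemma
\ref{end} is that of $L_j$. The three orbits are distinct, hence so are
the three components.
\end{proof}

\subsection{Proof of Theorem \ref{main}}
Let $D$, $U$ and $L$ be as in Lemma \ref{end}. By Lemma \ref{cyclic}, the
monodromy is a homomorphism
\[
\chi:\pi_1(U\setminus D)\ra Z_L\simeq\Z .
\]
By the definition of $B$, it is non-zero on the meridian of every
component of $D$. In view of Lemma \ref{three}, Proposition
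\ref{fibration} now gives a morphism $f:X\ra C$ onto a smooth projective
curve, with connected fibres, such that one nodal connected component
$D$ is the set $f^{-1}(c)$ for some $c\in C$. We keep the notation $U$
and $L$ for this component.

There is a dense Zariski open set $C^0\subset C\setminus\{c\}$ over which
$f$, and its restrictions to all intersections of components of $B_0$,
are smooth. Put $S^0=S\cap f^{-1}(C^0)$. By Ehresmann's theorem for
pairs, $S^0\ra C^0$ is a topological fibre bundle. Its fibre
$S_t=f^{-1}(t)\setminus B_0$ is the complement of a divisor in a
connected smooth variety, so it is connected. We get an exact sequence
\[
\pi_1(S_t)\ra\pi_1(S^0)\ra\pi_1(C^0)\ra 1 .
\]
The map $\pi_1(S^0)\ra\pi_1(S)$ is onto. Hence the monodromy group $K$ of
$\V$ on $S_t$ is a {\bf normal} subgroup of $\Gamma$.

Since $f$ is proper, $f^{-1}(t)\subset U\setminus D$ for $t\in C^0$ close
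to $c$. Taking the base point in such a fibre, we see that
$K\subset Z_L$. If $K$ were non-trivial, then by Lemma \ref{cyclic} the
line $L$ would be the only vanishing line preserved by $K$. It would then
be preserved by $\Gamma$, contrary to Zariski density. So $K$ is trivial.
The monodromy representation of $\pi_1(S^0)$ therefore factors through
$\pi_1(C^0)$, which is the second alternative of Theorem \ref{main}.
\qed

\section{Families with at least two moduli}

\subsection{Variations of Hodge structure}
We use two standard facts about a polarised integral variation of Hodge
structure on a smooth connected quasi-projective variety
(\cite[Section 7]{Sch}; see \cite[Section 4]{D1} for the geometric case).
The first is that the rational monodromy representation is semi-simple.
The second is the theorem of the fixed part: the Hodge components of a
flat global section are flat.

We also use the lemma of Kazhdan and Margulis \cite[Lemme 5.11]{D2}: a
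Lie subalgebra of $\mathfrak{sp}(V)$ which acts irreducibly on $V$, and
is generated by maps of the form $N_a:x\mapsto\omega(a,x)a$, is all of
$\mathfrak{sp}(V)$. The following consequence is of a well known kind.

\begin{lemma}\label{dense}
If the monodromy group $\Gamma$ of a simple polarised integral variation
of Hodge structure of odd weight contains a transvection, then $\Gamma$
is Zariski dense in $Sp(V)$.
\end{lemma}

\begin{proof}
After passing to a finite cover, we may assume that the Zariski closure
of $\Gamma$ is connected. The group still contains a transvection $T$,
with direction $v$, say. Write $V$ as a direct sum of simple
$\Q[\Gamma]$-modules. A summand on which $T$ acts non-trivially contains
$v$. So there is exactly one such summand $W$. It is spanned by
$\Gamma v$, and is not isomorphic to any other summand. Hence the
projection onto $W$ is a central idempotent of the algebra
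$\mathrm{End}_\Gamma(V)$.

By the theorem of the fixed part, this algebra is a Hodge substructure of
$\mathrm{End}(V)$ at every point of $S$. The circle group defining the
Hodge structure acts on $\mathrm{End}_\Gamma(V)\otimes\R$ by algebra
automorphisms. Being connected, it fixes each of the finitely many
central idempotents. Thus $W$ is a sub-variation, and $W=V$ by
simplicity.

Let $\mathfrak l$ be the Lie algebra generated by the $N_a$,
$a\in\Gamma v$. It is contained in the Lie algebra of the Zariski closure
of $\Gamma$. The Zariski closure of $\Gamma v$ is irreducible and spans
$V$, so it is not contained in a union of two hyperplanes. Hence, for any
$a,b\in\Gamma v$, there is $d\in\Gamma v$ with
$\omega(a,d)\,\omega(b,d)\neq 0$.

A non-zero $\mathfrak l$-submodule of $V$ is not orthogonal to some
$a\in\Gamma v$, and so contains $a$. For any $b\in\Gamma v$, it then
contains the vector $d$ just found, and hence $b$. Thus $\mathfrak l$
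acts irreducibly, and $\mathfrak l=\mathfrak{sp}(V)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{hodge}]
By Lemma \ref{dense}, Theorem \ref{main} applies. If $\Gamma$ has
infinite index, we obtain the fibration $S^0\ra C^0$ of section 4, on
whose fibres $S_t$ the monodromy is trivial. By the theorem of the fixed
part, the Hodge decomposition is flat along each $S_t$. These fibres have
codimension one, so the period map has rank at most one on $S^0$. Since
$S^0$ is dense in a finite \'etale cover of $S$, the rank is at most one
everywhere, contrary to the assumption.
\end{proof}

\begin{remark}
Simplicity is not a real restriction. On a finite cover, every polarised
variation is, over $\Q$, an orthogonal direct sum of simple ones, and a
transvection acts non-trivially on exactly one summand. Theorem
\ref{hodge} applies to this summand whenever its period map has rank at
least two.
\end{remark}

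\subsection{Calabi--Yau threefolds}
By a Calabi--Yau threefold we mean a smooth projective threefold $Y$ with
trivial canonical bundle and $b_1(Y)=0$. All of $H^3(Y,\Q)$ is then
primitive, and is polarised by the cup product. By the Picard--Lefschetz
formula, the hypothesis on the local monodromy in Corollary \ref{cy}
holds if the family degenerates to a threefold with one ordinary double
point, whose vanishing cycle is non-zero in rational homology.

\begin{proof}[Proof of Corollary \ref{cy}]
Let $Y$ be the fibre at a point $s$ where the Kodaira--Spencer map is
onto. Contraction with a non-zero holomorphic $3$-form identifies
$H^1(Y,T_Y)$ with $H^{2,1}(Y)$. By Griffiths' formula for the derivative
of the period map, a local generator of $H^{3,0}$ and its first
derivatives at $s$ span $H^{3,0}\oplus H^{2,1}$. In particular the period
map has rank at least $h^{2,1}\geq 2$ at $s$.

Suppose that, on a connected finite \'etale cover, the variation is the
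direct sum of a rational sub-variation and its orthogonal complement. The
line bundle $H^{3,0}$ lies in one of the two. This summand is stable
under differentiation, so it contains $H^{3,0}\oplus H^{2,1}$ at a point
over $s$. It is also stable under complex conjugation, so it is
everything. Thus the variation is simple, and Theorem \ref{hodge}
applies.
\end{proof}

\subsection{Abelian varieties and curves}

\begin{proof}[Proof of Corollary \ref{abelian}]
A rational sub-variation of $H_1$ on a finite \'etale cover comes from an
abelian subscheme \cite[4.4.3]{D1}. Since the geometric generic fibre is
simple, so is the variation. The period map is the map to the moduli
space, and so has generic rank at least two. The local monodromy $T$ of a
semi-stable degeneration satisfies $(T-1)^2=0$, and the rank of $T-1$ is
the toric rank. A symplectic map $T$ for which $T-1$ has rank one is a
transvection. Theorem \ref{hodge} now applies.
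\end{proof}

\begin{remark}
By the Torelli theorem, Corollary \ref{abelian} applies to any family of
smooth curves of genus $g\geq 2$ with at least two moduli, whose
geometric generic Jacobian is simple, and which degenerates to an
irreducible curve with one node. The monodromy group of such a family has
finite index in $Sp_{2g}(\Z)$.
\end{remark}

\begin{remark}
The mirror quintic family has $h^{2,1}=1$, satisfies all the other
hypotheses of Corollary \ref{cy}, and has thin monodromy \cite{BT}. Hence
the second alternative of Theorem \ref{main} cannot be omitted, and the
number two in Theorem \ref{hodge} and Corollary \ref{cy} is sharp. On the
other hand, two moduli alone do not imply arithmeticity, as the
non-arithmetic lattices in $PU(2,1)$ of \cite{DM} show. Those monodromy
groups commute with the action of a cyclotomic field other than $\Q$, and
so contain no transvection of the underlying rational vector space.
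\end{remark}

\end{document}
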